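\documentclass{article}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent\underline{\sl Pf}\par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}

\title{Moduli spaces of polarized extremal K\"ahler metrics without
$L^{\frac n2}$ curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study polarized extremal K\"ahler manifolds of any dimension with
bounded volume, Calabi energy and Sobolev constant. With no further
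assumption on curvature, we show that the set where the curvature radius
is at most $s$ has volume $O(s^4)$. Sequences of such manifolds therefore
subconverge smoothly outside a closed set of finite codimension four
Minkowski content. The exponent is optimal. In complex dimension at least
three the result is false without the polarization.
\end{abstract}
\tableofcontents

\section{Introduction}

Extremal metrics are the critical points of the Calabi energy $\int S^2$
in a K\"ahler class, where $S$ is the scalar curvature. Equivalently,
$\nabla^{1,0}S$ is holomorphic. Chen and Weber \cite{CW} proved that
compact extremal manifolds of real dimension $n$ subconverge to orbifolds
with isolated singularities, provided that the volume, diameter, Sobolev
constant and $\int|\Riem|^{n/2}$ are controlled. For $n>4$ the last
quantity is not controlled by topology, and it is unbounded in very simple
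degenerations. They asked what remains true with a bound on
$\int|\Riem|^2$ instead \cite[\S2.6]{CW}. Tian and Viaclovsky \cite{TV} had
conjectured that, once the K\"ahler class and the first two Chern classes
are fixed, limits of extremal metrics are singular only in codimension
four, along a subvariety.

We prove the codimension four statement for integral classes, under the
Sobolev constant bound used in both papers. Write $n=2m\ge4$ and
$\gamma=\frac n{n-2}$. Let $\mathcal P=\mathcal P(m,\Lambda,V,C_S)$ be the
space of triples $(M,L,\omega)$, where $M$ is a compact connected complex
$m$-manifold, $L$ is an ample line bundle, and $\omega\in2\pi c_1(L)$ is an
extremal metric such that
\begin{itemize}
\item[{\it i})] the Calabi energy is bounded: $\int_MS^2\le\Lambda$,
\item[{\it ii})] the volume is bounded: $\Vol M\le V$,
\item[{\it iii})] the Sobolev constant is bounded:
$\left(\int|u|^{2\gamma}\right)^{1/\gamma}\le C_S\int(|\nabla u|^2+u^2)$
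for all $u\in C^1(M)$.
\end{itemize}

When the Ricci curvature is bounded, codimension four estimates are due to
Cheeger--Colding--Tian \cite{CCT}, Cheeger--Naber \cite{CN},
Chen--Donaldson \cite{CD} and Jiang--Naber \cite{JN}. These rest on
Bishop--Gromov monotonicity, which is not available in $\mathcal P$.
Without a Ricci bound, the theory of \cite{TV}, \cite{And}, \cite{CW} treats
isolated singularities. The work closest to ours is that of Zhang and Zhou
\cite{ZZ1}, \cite{ZZ2} on polarized constant scalar curvature (cscK)
\emph{surfaces}. In \cite{ZZ1} they obtain the volume estimate below in that
case, together with convergence in a Hilbert scheme. The other higher
dimensional convergence theorems known to us, such as \cite{CC},
\cite{PTT}, \cite{FL}, concern a fixed complex manifold or a prescribed
degeneration.

The curvature radius is the $1$-Lipschitz function
\[
r(x)=\sup\{t\in(0,1]\,:\,|\Riem|\le t^{-2}\text{ on }B(x,t)\}.
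\]
The following estimate takes the place of $\epsilon$-regularity.

\begin{theorem}(cf. Theorem \ref{Volume})\label{Volume0}
There is $C=C(m,\Lambda,V,C_S)$ such that every member of $\mathcal P$
satisfies $\Vol\{r\le s\}\le Cs^4$ for all $s>0$.
\end{theorem}

\begin{theorem}[Weak compactness](cf. Theorem \ref{Compact})\label{Compact0}
Every sequence in $\mathcal P$ has a subsequence converging in the
Gromov--Hausdorff topology to a compact length space
$X=\mathcal R\sqcup\mathcal S$. Here $\mathcal R$ is an open dense extremal
K\"ahler manifold on which the convergence is smooth. For $0<s\le1$ the set
$\mathcal S$ can be covered by $Cs^{4-n}$ balls of radius $s$. In particular
$\mathcal H^{n-4}(\mathcal S)\le C$.
\end{theorem}

Neither the exponent nor the integrality can be dispensed with.

\begin{theorem}\label{Examples}
(a) For every $m\ge2$ there is a sequence in some $\mathcal P$ with
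$\mathcal H^{n-4}(\mathcal S)>0$.

(b) For every $m\ge3$ there is a sequence of projective cscK manifolds,
with $[\omega]/2\pi$ rational, satisfying (i)--(iii) uniformly and with
$\int|\Riem|^p$ bounded for each $p<\frac n2$, whose Gromov--Hausdorff limit
is not a smooth Riemannian manifold near any point.
\end{theorem}

Thus for arbitrary K\"ahler classes the exponent $\frac n2$ in \cite{CW}
cannot be lowered, while for integral classes no hypothesis on $\Riem$ is
needed.

We prove Theorem \ref{Volume0} by contradiction. At the worst scale we blow
up at a randomly chosen point, in the manner of Benjamini--Schramm
\cite{BS} and Ab\'ert--Biringer \cite{AB}. Almost every blow-up is an open
subset of a flat cone $\C^m/G$. The Riemann--Roch theorem shows that, almost
surely, no holomorphic section is lost in the limit. Sections twisted by
positive and by negative powers of the canonical bundle then bound the
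volume form from both sides, and this removes all singularities except the
fixed points of $G$. Finally, the fixed points would make a positive
contribution to the Hilbert polynomial, larger than its coefficients allow.

The transplanting of sections follows Donaldson--Sun \cite{DS}. The use of
Riemann--Roch and Moser iteration in place of H\"ormander's estimate appears
for surfaces in \cite{ZZ1}. The last step in removing singularities uses
estimates of Cheng--Xu \cite{CX} and Chen--Cheng \cite{CC}.

{\bf Remark.} We do not prove the subvariety part of the conjecture in
\cite{TV}. Theorems \ref{Volume0} and \ref{Compact0} also say nothing about
irrational classes, which \cite{CW} allows. They are new for $m\ge3$.

{\bf Organization.} Section \ref{Prelim} gives the a priori bounds, and
Section \ref{Analytic} three independent lemmas. The volume estimate is
proved in Section \ref{Regularity} and compactness in Section
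\ref{WeakCompactness}. The examples are in the appendix.

\section{Preliminaries on polarized K\"ahler geometry}\label{Prelim}

\subsection{Notation}

Locally $\omega=\sqrt{-1}g_{a\bar b}\,dz^a\wedge d\bar z^b$. We put
$dv=\omega^m/m!$, $\triangle=g^{a\bar b}\partial_a\partial_{\bar b}$ and
$F=\log\det(g_{a\bar b})$, so that $\Ric_{a\bar b}=-F_{a\bar b}$ and
$S=-\triangle F$. The bundle $L$ carries a Hermitian metric of curvature
$\omega$, and the canonical bundle $K$ carries the metric induced by
$\omega$. On $\C^m$ we use $\omega_0=\ddb|z|^2$.

Condition ({\it iii}) gives
\begin{equation}\label{noncollapse}
\Vol B(x,t)\ge\kappa t^n\qquad(0<t\le1),
\end{equation}
so ({\it ii}) bounds the diameter. The Cheeger--Gromov--Taylor estimate, and
the $\epsilon$-regularity theorem \cite[Theorem 1.2]{CW} on a ball whose
radius is a small multiple of $r$, give
\begin{equation}\label{boundedgeom}
{\rm inj}\ge cr,\qquad|\nabla^p\Riem|\le C_p\,r^{-2-p}.
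\end{equation}

\subsection{{\it A priori} bounds}

\begin{lemma}\label{Apriori}
The pairs $(M,L)$ occurring in $\mathcal P$ form a bounded family, and
\[
\sup|S|+\int|\Riem|^2+\int|\triangle S|\le C.
\]
\end{lemma}
\pf
The function $S$ is the Hamiltonian of a holomorphic Killing field, and so
defines a lift of this field to $L$. The weights of the action on
$H^0(L^k)$, divided by $k$, lie in $[\min S,\max S]$. By equivariant
Riemann--Roch their distribution converges to that of $S$. If $L^{k_0}$ is
very ample, some eigensection $\sigma$ of it is nonzero at a maximum point
of $S$, and hence has weight $k_0\max S$. Multiplication by $\sigma^{3l}$
embeds $H^0(L^{lk_0})$ in $H^0(L^{4lk_0})$. Letting $l\to\infty$, we see
that $S\ge\frac34\max S+\frac14\min S$ on a fraction at least $4^{-m}$ of
$M$. The same holds for $-S$. Thus $|S|\ge\frac12\sup|S|$ on a set of volume
at least $4^{-m}\Vol M$. Since $\Vol M\ge(2\pi)^m/m!$, condition ({\it i})
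bounds $\sup|S|$.

Now $L^m$ and $|K\cdot L^{m-1}|$ are bounded. By Koll\'ar--Matsusaka
\cite{KM} a fixed power of $L$ is very ample, so the family is bounded. By
Chern--Weil theory $\int|\Riem|^2$ is a linear combination of $\int S^2$,
$c_1^2L^{m-2}$ and $c_2L^{m-2}$. Finally,
$\int|\nabla\overline\nabla S|^2\le C\sup S^2\int|\Ric|^2$ by
\cite[Proposition 2.1]{CW}. \qed

\subsection{Bergman functions}

For integers $k\ge1$ and $j$, take an orthonormal basis $\{s_\alpha\}$ of
$H^0(K^j\otimes L^k)$ and set
\[
\beta_{k,j}=\Big(\frac{2\pi}k\Big)^m\sum_\alpha|s_\alpha|^2,\qquad
E_{k,j}=\beta_{k,j}-1-\Big(\frac12-j\Big)\frac Sk .
\]
Recall that $\sum|s_\alpha(x)|^2$ is the maximum of $|s(x)|^2$ over
holomorphic sections of unit $L^2$ norm.

\begin{lemma}\label{Bergman}
On $\mathcal P$ the following hold, with $C_j$ independent of $k$.
\begin{itemize}
\item[(a)] $\beta_{k,j}\le C_j$.
\item[(b)] $\left|\int E_{k,j}\right|\le C_jk^{-2}$.
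\item[(c)] At points where $kr^2\ge1$,
\[
E_{k,j}\le C_jk^{-2}\left(|\Riem|^2+|\triangle S|\right)+C_jk^{-3}r^{-6}.
\]
For $j=1$ the same bound holds for $|E_{k,1}|$.
\end{itemize}
\end{lemma}
\pf
A holomorphic section satisfies $\triangle|s|\ge-\frac12(mk+|jS|)|s|$, so
Moser iteration gives (a). Since the family is bounded, $(j-1)K+kL$ is ample
for $k\ge k_j$. For such $k$, (b) follows from Kodaira vanishing and
Riemann--Roch, all Chern numbers being bounded. For $k<k_j$ it follows from
(a).

For (c), rescale so that $r(x)=1$. This replaces $k$ by $k'=kr(x)^2$, and by
(\ref{boundedgeom}) there is a holomorphic chart at $x$ with uniform
$C^\infty$ bounds. Fix a large $p$. The local construction of \cite{BBS}
gives a section $e_x$ supported in the chart, with
$\|\bar\partial e_x\|=O(k'^{-p})$, such that in a unit frame at $x$
\[
s(x)=\langle s,e_x\rangle_{L^2}+O(k'^{-p})\|s\|
\]
for all holomorphic $s$. Moreover $(2\pi/k')^m\|e_x\|^2$ has the usual
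Bergman expansion. Its coefficients of order $0$ and $1$ are $1$ and
$(\frac12-j)S$. The next is a linear combination of $\triangle S$, $S^2$,
$|\Ric|^2$ and $|\Riem|^2$; see \cite[\S4.1]{MM}.

Up to a negligible error, $\sum|s_\alpha(x)|^2=\|\Pi e_x\|^2\le\|e_x\|^2$,
where $\Pi$ is the projection onto global holomorphic sections. This gives
the upper bound. For $j=1$, H\"ormander's estimate needs no assumption on
the Ricci curvature and gives
$\|e_x-\Pi e_x\|^2\le k'^{-1}\|\bar\partial e_x\|^2$. This gives the lower
bound. \qed

\subsection{Open questions}

\begin{prob}
In Theorem \ref{Compact0}, is $\mathcal R$ connected? Is $X$ a complex
space in which $\mathcal S$ is a subvariety?
\end{prob}

\begin{prob}
Can (iii) be replaced by (\ref{noncollapse})? For cscK surfaces it can
\cite{ZZ1}.
\end{prob}

\section{Analytic Lemmas}\label{Analytic}

The first lemma identifies the flat manifolds that will occur as blow-ups.

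\begin{lemma}[Flat limits]\label{Flat}
Let $(Z,g)$ be a connected flat K\"ahler $m$-manifold. Let $r>0$ be a
$1$-Lipschitz function such that $r^{-2}g$ is complete and
${\rm inj}\ge cr$. Assume that
\begin{itemize}
\item[(a)] $\|u\|_{2\gamma}^2\le C_S\|\nabla u\|_2^2$ for compactly
supported $u$;
\item[(b)] there is a $C^1$ function $h>0$ with $\triangle h=h$ outside a
compact set and $\int h(1+r^{-3})<\infty$.
\end{itemize}
Then $Z=(\C^m\setminus\Sigma)/G$, where $\Sigma$ is closed of Hausdorff
dimension at most $n-3$, and $G\subset U(m)$ acts freely off $\Sigma$ and
has order at most $N_0(m,C_S)$. Moreover $r\le\dist(\cdot,\Sigma)$ and
$r^{-3}\in L^1_{loc}(\C^m)$.
\end{lemma}
\pf
\noindent\underline{\sl Step I: Integrability on balls.}
Take a partition of unity subordinate to a cover, of bounded multiplicity,
by balls of radius comparable to $r$. Its partial sums are compactly
supported functions $0\le\chi_l\le1$, eventually equal to $1$ on each
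compact set, with
\[
r|\nabla\chi_l|+r^2|\nabla^2\chi_l|\le C.
\]
The interior gradient estimate gives $|\nabla h|\le C(1+r^{-1})h$. Choose
$C_0$ so large that $u=(|\nabla h|-C_0h)_+$ vanishes near the compact set in
(b). Since $g$ is flat, Kato's inequality gives $\triangle u\ge u$ weakly
on $Z$. As $ur^{-2}$ is integrable,
$\int u\chi_l\le\int u\triangle\chi_l\to0$. Hence $u=0$, that is,
$|\nabla\log h|\le C_0$. By (b),
\begin{equation}\label{ballint}
\int_{B(x,t)}(1+r^{-3})<\infty\qquad\text{for all }t.
\end{equation}

\noindent\underline{\sl Step II: The developing map is injective.}
Geodesics from $y$ exist up to length $r(y)$, because $r^{-2}g$ is complete.
For an orthonormal frame $f$ and $v\in\mathbb R^2\subset\mathbb R^n$, let
$T_vf$ be the parallel translate of $f$ along $t\mapsto\exp(tf(v))$,
$0\le t\le1$, whenever this is defined. Each $T_v$ is injective and
preserves the natural measure on the frame bundle. By (\ref{ballint}) and
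Fubini's theorem, for almost every $f$ the function $r(\exp f(v))^{-2}$ is
integrable over each bounded part of its domain in $\mathbb R^2$.

For such $f$ the domain is all of $\mathbb R^2$. Otherwise the largest open
disc about $0$ in the domain has a boundary point $v_0$ outside the domain.
Then $r(\exp f(tv_0))\to0$ as $t\uparrow1$. The Lipschitz property gives
$r(\exp f(v))\le|v-v_0|$ on the disc, contradicting integrability. So for
almost every $y$, the map $\exp_y$ is defined on almost every real
$2$-plane.

Let $D:\tilde Z\to\C^m$ be the developing map of the universal cover, and
put $e_y(z)=\exp_y\big((dD)^{-1}(z-Dy)\big)$. If $e_y$ is defined on a plane
through $Dy$, it is a lift of that plane. Thus $e_{y'}(z)=e_y(z)$ whenever
$z,z'$ lie in the plane and $y'=e_y(z')$. It follows that for almost every
$y$, and almost every $y'\in B(y,r(y))$, the maps $e_y$ and $e_{y'}$ are
defined and equal almost everywhere on $\C^m$. Since $\tilde Z$ is
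connected, almost all $e_y$ agree almost everywhere with a single map $e$.
Therefore $e\circ D={\rm id}$ almost everywhere. If $D$ identified two
points, it would identify two disjoint open sets, which is now impossible.
Hence $\tilde Z=\C^m\setminus\Sigma$ with $\Sigma$ closed and null, and
$r\le\dist(\cdot,\Sigma)$. Almost every segment misses $\Sigma$, so the
intrinsic distance on $\tilde Z$ is the Euclidean one.

\noindent\underline{\sl Step III: The group is finite.}
The deck group $G$ acts by holomorphic isometries of $\C^m$. By
(\ref{ballint}), $\int_{B(x,t)}|\nabla\chi_l|^2\to0$. So (a) holds for
Lipschitz functions of bounded support, and the usual iteration gives
$\Vol B(x,t)\ge\kappa(m,C_S)t^n$ for all $t>0$. If $G$ has $p$ distinct
elements, every point of $B(x,t)$ has $p$ preimages in a Euclidean ball of
radius $t+O(1)$. Letting $t\to\infty$ bounds $p$. So $G$ is finite and
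fixes a point, which we take as the origin. Finally, (\ref{ballint}) shows
that the $s$-neighborhood of $\Sigma$ locally has volume $O(s^3)$, which
gives the dimension bound. \qed

The second lemma gives regularity in a holomorphic chart. We use the
following result of Cheng and Xu \cite[Theorem 1.3]{CX}. Let
$B_{1-\delta}\subset\Omega\subset B_{1+\delta}\subset\C^m$, and let
$u\in C^2(\Omega)\cap C(\overline\Omega)$ be plurisubharmonic and zero on
$\partial\Omega$, with $|\det u_{a\bar b}-1|\le\epsilon$. If $1<p<\infty$,
$\delta\le\delta(m)$ and $\epsilon\le\epsilon(m,p)$, then
$\|u\|_{W^{2,p}(B_{1/2})}\le C(m,p)$.

\begin{lemma}[Regularity in a chart]\label{Chart}
Let $\omega_i=\ddb\phi_i$ be K\"ahler metrics on a ball about $o\in\C^m$,
satisfying (iii) for compactly supported functions. Assume that
$\phi_i\to|z|^2$ uniformly and $F_i\to0$ almost everywhere. Assume also
that $F_i$, $S_i$ and the coordinate components of $\nabla^{1,0}S_i$ are
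uniformly bounded. Then on a smaller ball the $\omega_i$ are uniformly
equivalent to $\omega_0$ and have uniformly bounded curvature.
\end{lemma}
\pf
We first show that $F_i\to0$ uniformly near $o$. Fix a small radius $\rho$,
and let $\eta>0$. For $y$ near $o$ put
\[
u=\pm F_i-A\left(\phi_i-|z|^2+|z-y|^2\right)-\eta
\qquad\text{on }|z-y|\le\rho .
\]
For a fixed large $A$ and all large $i$, we have $u<0$ on the boundary and
$\triangle u\ge-C$. The set $\{u>0\}$ lies in $\{|F_i|>\eta/2\}$, whose
$\omega_i$-volume tends to zero. De Giorgi iteration with ({\it iii}) gives
$\sup u\le C\Vol\{u>0\}^{1/m}\to0$. So $|F_i(y)|\le\eta+o(1)$, uniformly
in $y$.

We now drop the index $i$ and shrink the ball as needed. After subtracting
an affine function and scaling, the theorem of Cheng and Xu applies to a
sublevel set of $\phi$. Thus $T={\rm tr}_{\omega_0}\omega$ and
$Q={\rm tr}_\omega\omega_0\le CT^{m-1}$ are bounded in $L^{2m}$. A
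Euclidean cutoff satisfies $|\nabla\chi|^2\le CQ|d\chi|_{\omega_0}^2$.
Since $2m>n/2$, local Moser iteration can be run with these cutoffs and
with potentials bounded by $C(1+T)$.

As in \cite{CC}, the Ricci term cancels in the identity
\begin{align*}
e^{-F/2}\triangle\big(e^{F/2}|\partial F|^2\big)
={}&|F_{,ab}+\tfrac12F_aF_b|^2+|F_{a\bar b}|^2\\
&-2\,{\rm Re}\langle\partial S,\partial F\rangle-\tfrac12S|\partial F|^2 .
\end{align*}
We have $|\partial S|^2\le CT$, so $w=1+e^{F/2}|\partial F|^2$ satisfies
$\triangle w\ge-C(1+T)w$. Testing $\triangle F=-S$ against $\chi^2F$ bounds
$w$ in $L^1$. Hence $|\partial F|\le C$.

Next, for a holomorphic function $f$ we have, in a unitary frame,
\[
\triangle|\partial f|^2=|f_{,ab}|^2-F_{a\bar b}\overline{f_a}f_b
=|f_{,ab}|^2+F_a\overline{f_{,ab}}f_b
-\nabla_{\bar b}\big(F_a\overline{f_a}f_b\big).
\]
Summing over the coordinate functions gives
$\triangle Q+{\rm div}\,\xi\ge-CQ$ with $|\xi|\le CQ$. Moser iteration
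bounds $Q$. So $\omega$ is uniformly equivalent to $\omega_0$, and $F$ and
$S$ are uniformly Lipschitz. For the equation $\det\phi_{a\bar b}=e^F$,
bounds on $\phi$, on $\phi_{a\bar b}$ and on $F$ in $C^\alpha$ give an
interior $C^{2,\alpha}$ bound \cite{Wan}. Schauder theory then bounds $F$ in
$C^{2,\alpha}$ and $\phi$ in $C^{4,\alpha}$. \qed

The third lemma determines a sign. If a finite group $G\subset U(2)$ acts
freely on $\mathbb S^3$, put
\[
c(G)=\frac1{|G|}\sum_{g\ne1}\frac1{\det(1-g)}
=\frac1{|G|}\sum_{g\ne1}\frac{\det g}{\det(1-g)} .
\]
Replacing $g$ by $g^{-1}$ shows that the two sums are equal and real.

\begin{lemma}[Stein fillings]\label{Filling}
Let $G\ne1$, and let $Y$ be a compact Stein domain of complex dimension two
with boundary $\mathbb S^3/G$. Assume that near $\partial Y$ its almost
complex structure is homotopic to that of $\{|z|\le1\}/G$. If $c_1(Y)$ is
torsion, then $c(G)>0$.
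\end{lemma}
\pf
Since $Y$ has handles of index at most two, $b_3(Y)=0$ and
$\pi_1(\partial Y)$ surjects onto $\pi_1(Y)$, so $b_1(Y)=0$. A symplectic
filling of a $3$-manifold admitting positive scalar curvature has $b_2^+=0$
\cite[Theorem 1.4]{Lis}. So the Euler number is $e=1+b_2$ and the signature
is $\tau=-b_2$.

Choose an almost Hermitian structure and a unitary connection that are the
standard flat ones near $\partial Y$. The Chern forms have compact support,
and $\int c_1^2=0$. Gauss--Bonnet gives $\int c_2=e-1/|G|$. Writing
$e^{\sqrt{-1}\theta_1},e^{\sqrt{-1}\theta_2}$ for the eigenvalues of $g$,
the signature formula of \cite{APS} reads
\[
\tau=\frac13\int(c_1^2-2c_2)
+\frac1{|G|}\sum_{g\ne1}\cot\frac{\theta_1}2\cot\frac{\theta_2}2 .
\]
Also
${\rm Re}\det(1-g)^{-1}=\frac14(1-\cot\frac{\theta_1}2\cot\frac{\theta_2}2)$.
Therefore
\[
12\,c(G)=3-3\tau-2e-\frac1{|G|}=b_2+1-\frac1{|G|}>0 .
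\]
\qed

\section{Regularity of sectional curvature}\label{Regularity}

\subsection{Statement of the estimate, and the blow-up measure}

\begin{theorem}\label{Volume}
There is $C=C(m,\Lambda,V,C_S)$ such that $\Vol\{r\le s\}\le Cs^4$ for all
members of $\mathcal P$ and all $s>0$.
\end{theorem}

The proof occupies this section. Suppose the theorem fails. Then there are
$(M_i,L_i,\omega_i)\in\mathcal P$ with
\[
a_i=\max_{k\in\mathbb N}\,k^2\Vol\{r\le k^{-1/2}\}\to\infty .
\]
The maximum is attained at some $k_i$, and $k_i\to\infty$ by ({\it ii}).
From now on we replace $(L_i,\omega_i,r)$ by
$(L_i^{k_i},k_i\omega_i,\sqrt{k_i}\,r)$. The new $\beta_{\lambda,j}$ is the
old $\beta_{\lambda k_i,j}$, and the term $u^2$ in ({\it iii}) acquires the
factor $k_i^{-1}$. Put $\mu_i=dv/(a_ik_i^{m-2})$. The choice of $k_i$ and
Lemma \ref{Apriori} give
\begin{gather}
\mu_i\{r\le1\}=1,\qquad\mu_i\{r\le t\}\le4t^4\quad(t>0),\label{mass}\\
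\sup|S|\to0,\qquad
\int\left(|\Riem|^2+|\triangle S|\right)d\mu_i\le C/a_i\to0.\label{small}
\end{gather}

Regard $(M_i,x)$ as a pointed K\"ahler manifold carrying the functions $r$
and $\beta_{\lambda,j}$, for $\lambda\in\mathbb N$ and $j\in\mathbb Z$. Let
$\mathcal X$ be the set of isomorphism classes of these objects and of their
limits. Convergence means smooth Cheeger--Gromov convergence of $(g,J)$, and
uniform convergence of each function, on every ball about the base point in
the metric $r^{-2}g$. Thus a limit $(Z,x)$ is connected, and $r^{-2}g$ is
complete on it.

By (\ref{boundedgeom}), Lemma \ref{Bergman}(a) and Cauchy's estimates,
$\mathcal X$ is locally compact and metrizable, and the sets
\[
\Omega_A=\{1/A<r(x)<A\}
\]
are relatively compact. We view $\mu_i$ as a measure on $\mathcal X$, and
evaluate functions at the base point. A subsequence converges weakly to a
Radon measure $\mu$. By (\ref{mass}),
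\begin{equation}\label{limitmass}
\mu\{\tfrac12\le r\le1\}\ge\tfrac34,\qquad\mu\{r<t\}\le4t^4 .
\end{equation}
Every point of the support of $\mu$ is the limit of a sequence $(M_i,x_i)$
with $i\to\infty$.

For every Borel function $T\ge0$ of doubly pointed isomorphism classes we
have the mass transport principle (cf. \cite{AB})
\begin{equation}\label{MTP}
\int\!\!\int_ZT(Z,x,y)\,dv(y)\,d\mu=\int\!\!\int_ZT(Z,y,x)\,dv(y)\,d\mu .
\end{equation}
For $\mu_i$ this is Fubini's theorem. It passes to the limit for continuous
$T$ of compact support, and such $T$ determine the two Radon measures in
question. In particular, a Borel property which holds for almost every
$(Z,x)$ holds, almost surely, at almost every point of $Z$.

Below, $A\to\infty$ through values for which $\mu(\partial\Omega_A)=0$.

\begin{lemma}\label{RR}
For all $\lambda$ and $j$,
\[
\liminf_{A\to\infty}\int_{\Omega_A}(\beta_{\lambda,j}-1)\,d\mu\ge0,\qquad
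\lim_{A\to\infty}\int_{\Omega_A}(\beta_{\lambda,1}-1)\,d\mu=0 .
\]
\end{lemma}
\pf
Lemma \ref{Bergman}(b) gives $\int E_{\lambda,j}\,d\mu_i=O(1/a_i)$. By
(\ref{mass}) and Lemma \ref{Bergman}(a), the set $\{r\le1/A\}$ contributes
$O(A^{-4})$. By Lemma \ref{Bergman}(c), (\ref{small}) and (\ref{mass}), the
set $\{r\ge A\}$ contributes at most
\[
o(1)+C\int_{r\ge A}r^{-6}\,d\mu_i\le o(1)+CA^{-2}.
\]
For $j=1$ this also bounds the absolute value of the contribution. On
$\Omega_A$ the term containing $S$ tends to zero. Let $i\to\infty$ and then
$A\to\infty$. \qed

\subsection{Almost every blow-up is flat}

\begin{proposition}\label{Typical}
For $\mu$-almost every $(Z,x)$ the conclusion of Lemma \ref{Flat} holds,
with $\Sigma\ne\varnothing$.
\end{proposition}
\pf
By (\ref{small}), $\int|\Riem|^2d\mu=0$, so almost every $Z$ is flat by
(\ref{MTP}). Hypothesis (a) of Lemma \ref{Flat} is the limit of ({\it iii}).

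To verify (b), fix $A$. For $x\in\Omega_A\subset M_i$ solve
\[
h_x-\triangle h_x=\mathbf 1_{B(x,1/(2A))}\qquad\text{on }M_i .
\]
Then $0<h_x\le1$. The right side has integral at most $C$ over $M_i$. At
each fixed point, its integral over $x\in\Omega_A$ is also at most $C$.
Both bounds follow from volume comparison below the curvature radius. Hence
$\int h_x\,dv\le C$ and, by the maximum principle,
$\int_{\Omega_A}h_x(y)\,dv(x)\le C$ for all $y$. Put
$I(x)=\int h_x(1+r^{-3})\,dv$. Then (\ref{mass}) gives
\[
\int_{\Omega_A}I\,d\mu_i\le C\mu_i(\Omega_A)+C\int_{r\le1}r^{-3}\,d\mu_i
\le C(A).
\]
Let $\mathcal X_t$ be the closed set of subsequential limits, as
$i\to\infty$, of points $x_i\in\Omega_A\subset M_i$ with $I(x_i)\le t$. On
any compact subset of $\Omega_A\setminus\mathcal X_t$ we have $I>t$ for
large $i$. So $\mu(\Omega_A\setminus\mathcal X_t)\le C(A)/t$. For a point of
$\mathcal X_t$, the functions $h_{x_i}$ subconverge in $C^1_{loc}$ to a
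solution $h$ of the same equation. It is positive by the strong maximum
principle, and satisfies (b) by Fatou's lemma.

If $\Sigma$ were empty, $Z$ would be complete and flat. This would force
$r(x_i)\to\infty$, whereas $r(x)$ is finite. \qed

\subsection{Convergence of holomorphic sections}

Fix an integer $N\ge2$ divisible by $N_0!$. From now on $\lambda$ is a
positive multiple of $N$. Let $Z=(\C^m\setminus\Sigma)/G$ be as in
Proposition \ref{Typical}, and choose a sequence $(M_i,x_i)$ converging to
$(Z,x)$.

Along a subsequence the $L_i$, with their unitary connections, converge on
compact subsets of $Z$. Since $\C^m\setminus\Sigma$ is simply connected, the
limit pulls back to the trivial bundle with weight $e^{-|z|^2}$. The group
$G$ acts on it through a character, whose $\lambda$-th power is trivial.
Holomorphic functions extend across $\Sigma$, because
$\mathcal H^{n-2}(\Sigma)=0$. So the $L^2$ holomorphic sections of
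$K^j\otimes L^\lambda$ on $Z$ form the space
\[
\mathcal F_{\lambda,j}=\Big\{f\in\mathcal O(\C^m):
(\det g)^jf(gz)=f(z)\ \ \forall g\in G,\ \
\int_Z|f|^2e^{-\lambda|z|^2}<\infty\Big\}.
\]
Averaging the reproducing kernel of $\C^m$ shows that its Bergman function
is
\begin{equation}\label{model}
b_{\lambda,j}(z)=\sum_{g\in G}(\det g)^j\,
e^{\lambda(\langle gz,z\rangle-|z|^2)} .
\end{equation}
This depends only on $j$ modulo $N$. Equivariant polynomials have arbitrary
jets at a point with trivial stabilizer, so $b_{\lambda,j}>0$ on $Z$.

Sections of unit norm on $M_i$ subconverge to elements of
$\mathcal F_{\lambda,j}$ of norm at most one. Hence
\begin{equation}\label{upper}
\beta_{\lambda,j}\le b_{\lambda,j}\qquad\text{on }Z .
\end{equation}
Call $f\in\mathcal F_{\lambda,j}$ a \emph{strong limit} if there are
$s_i\in H^0(M_i,K^j\otimes L_i^\lambda)$ converging to $f$ smoothly on
compact subsets of $Z$, with $\|s_i\|\to\|f\|$. The norm condition says that
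no mass escapes from compact sets, so strong limits form a closed linear
subspace.

\begin{lemma}\label{Strong}
If $\beta_{\lambda,j}=b_{\lambda,j}$ on $Z$, then every element of
$\mathcal F_{\lambda,j}$ is a strong limit.
\end{lemma}
\pf
Let $y_i\to y\in Z$, and let $s_i$ maximize $|s(y_i)|$ among sections of
unit norm. Any limit of the $s_i$ has norm at most one and attains the
extremal value at $y$. Up to a phase it is therefore the normalized
reproducing kernel at $y$, and it has norm one. These kernels span a dense
subspace. \qed

\begin{proposition}\label{NoLoss}
Almost surely, $\beta_{\lambda,j}=b_{\lambda,j}$ on $Z$ for all $\lambda$
and for $j=1$ and $j=1-N$.
\end{proposition}
\pf
Let $f\in\mathcal F_{\lambda,1}$. Let $\zeta$ be the product of a cutoff
function of a large Euclidean ball with the function $\chi_l$ from Lemma
\ref{Flat}. Since $r^{-2}\in L^1_{loc}(\C^m)$, we can make
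$\|f-\zeta f\|$ and $\|\bar\partial(\zeta f)\|$ as small as we like.
Transplant $\zeta f$ to $M_i$ and correct it by H\"ormander's estimate for
$K\otimes L_i^\lambda$. A diagonal argument shows that $f$ is a strong
limit. With (\ref{upper}), this gives $\beta_{\lambda,1}=b_{\lambda,1}$.

Now $\beta_{\lambda,1-N}\le b_{\lambda,1-N}=\beta_{\lambda,1}$ almost
surely. On the other hand, Lemma \ref{RR} gives
\[
\limsup_{A\to\infty}\int_{\Omega_A}
(\beta_{\lambda,1}-\beta_{\lambda,1-N})\,d\mu\le0 .
\]
So the two functions agree $\mu$-almost everywhere. By (\ref{MTP}) and
continuity, they almost surely agree on all of $Z$. \qed

\subsection{Removing curvature singularities}

\begin{proposition}\label{Removal}
If $Z$ satisfies the conclusion of Proposition \ref{NoLoss}, then every
point of $\Sigma$ is fixed by a nontrivial element of $G$.
\end{proposition}
\pf
Suppose that $o\in\Sigma$ has trivial stabilizer.

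\noindent\underline{\sl Step I: A chart across $\Sigma$.}
Choose $f_0,\dots,f_m\in\mathcal F_{N,1}$ and a ball $B$ about $o$ such that
$\overline B$ embeds in $\C^m/G$, $f_0$ has no zero in $B$, and
$\Theta=(f_1/f_0,\dots,f_m/f_0)$ embeds $B$ in $\C^m$. Let
$\sigma_{a,i}\to f_a$ be sections given by Lemma \ref{Strong}, and put
$\Theta_i=(\sigma_{a,i}/\sigma_{0,i})_{a\ge1}$. The holomorphic maps
$\Theta^{-1}\circ\Theta_i$ converge smoothly to the identity on compact
subsets of $B\setminus\Sigma$. Their inverses $\Phi_i$ are defined on any
such subset for large $i$, and $\Phi_i^*\omega_i\to\omega_0$ smoothly. They
take values in
\[
U_i=M_i\setminus\{\sigma_{0,i}=0\}.
\]
Since $k_i\to\infty$ and the original family is bounded,
$K\otimes L_i^N$ is ample for large $i$. So $U_i$ is an affine variety.

As $\mathcal H^{n-2}(\Sigma)=0$, almost every complex line through $o$ meets
$\Sigma$ only at $o$. Fix such a line. Almost every line parallel to it
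misses $\Sigma$. Hence there are a polydisc $P=D\times P'\Subset B$ centered
at $o$, an annulus $D'\subset D$ adjacent to $\partial D$, and a nonempty
open set $P''\subset P'$, such that the Hartogs figure
\[
H=(D'\times P')\cup(D\times P'')
\]
has closure disjoint from $\Sigma$. Holomorphic functions on $H$ extend to
$P$ with the same supremum. So $\Phi_i|_H$ extends to a holomorphic map
$P\to U_i$. The identity $\Theta_i\circ\Phi_i=\Theta$ persists, and the
extension is an open embedding. Since $P\setminus\Sigma$ is connected, the
extension agrees with the original map on each compact subset of
$P\setminus\Sigma$ for large $i$. We pull everything back to $P$.

\noindent\underline{\sl Step II: Bounds on the potential and the volume
form.}
Define $\phi_i$ on $P$ by
$|\sigma_{0,i}|^2=|f_0|^2e^{-N\phi_i-F_i}$. Then $\omega_i=\ddb\phi_i$, and
off $\Sigma$ we have $\phi_i\to|z|^2$ and $F_i\to0$ locally smoothly. By the
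maximum principle on the discs $D\times\{w\}$, the $\phi_i$ are uniformly
bounded above. Fix a ball $B'\Subset P$ about $o$. Hartogs' lemma for
plurisubharmonic functions gives
\begin{equation}\label{phiupper}
\phi_i\le|z|^2+o(1)\qquad\text{on }B'.
\end{equation}

Let $j\in\{1,1-N\}$, and let $f\in\mathcal F_{\lambda,j}$ have unit norm. It
is the strong limit of sections $s_i$. On $P$ we can write
$|s_i|^2=|u_i|^2e^{-\lambda\phi_i-jF_i}$ with $u_i$ holomorphic, and
$|u_i|\to|f|$ off $\Sigma$. The $u_i$ are bounded on $H$, hence on $P$. So
by Montel's theorem $|u_i|\to|f|$ uniformly on $B'$. Lemma
\ref{Bergman}(a) gives
\[
|u_i|^2e^{-\lambda\phi_i-jF_i}\le C\lambda^m .
\]
By (\ref{model}), $b_{\lambda,j}>\frac12$ on $\overline{B'}$ when $\lambda$
is large. Then each point of $\overline{B'}$ has a neighborhood on which
some $f$ of unit norm satisfies
$|f|^2e^{-\lambda|z|^2}>\frac12(\lambda/2\pi)^m$. Taking a finite cover, we
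get
\begin{equation}\label{twosided}
\lambda(|z|^2-\phi_i)-F_i\le C,\qquad
\lambda(|z|^2-\phi_i)+(N-1)F_i\le C
\end{equation}
on $B'$ for $i\ge i(\lambda)$, with $C$ independent of $\lambda$.

A convex combination of these inequalities gives
$|z|^2-\phi_i\le C/\lambda$. Together with (\ref{phiupper}), this shows that
$\phi_i\to|z|^2$ uniformly on $B'$. Then (\ref{twosided}), for one fixed
$\lambda$, bounds $|F_i|$.

\noindent\underline{\sl Step III: Conclusion.}
The components of $\nabla^{1,0}S_i$ are holomorphic and bounded on $H$,
hence bounded on $P$. So Lemma \ref{Chart} applies, and the curvature radius
of $M_i$ has a uniform positive lower bound on the image of a neighborhood
of $o$. This contradicts $r\le\dist(\cdot,\Sigma)$. \qed

\subsection{Excluding the quotient singularities}

We now know that, almost surely, $G\ne1$ and $\Sigma$ is the union of the
fixed subspaces of the nontrivial elements of $G$. These have complex
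codimension at least two, since $\dim\Sigma\le n-3$. There are finitely many
conjugacy classes of such groups. Let $\mathcal X^G\subset\mathcal X$ be the
Borel set of limits of this form with group $G$.

Let $W$ be the subspace fixed by all of $G$, and let $d\ge2$ be its complex
codimension. Then $Z=W\times Z'$, with $Z'$ of full measure in $W^\perp/G$.
Write $x=(x_W,x')$. Let $f_1,f_2\ge0$ be functions on $Z'$ that are
invariant under the holomorphic isometries of $Z$. Apply (\ref{MTP}) to the
function equal to $f_1(x')f_2(y')\mathbf 1_{|x_W-y_W|<1}$ on limits with
group $G$, and to zero otherwise. This gives
\[
\int_{\mathcal X^G}f_1\,d\mu\int_{Z'}f_2
=\int_{\mathcal X^G}f_2\,d\mu\int_{Z'}f_1 .
\]
Take $f_2$ to be the indicator function of $\{\dist(\cdot,W)<1\}$. Since
$r\le\dist(\cdot,W)$, its $\mu$-integral is finite. We obtain a number
$w_G\in[0,\infty)$ such that
\begin{equation}\label{disintegration}
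\int_{\mathcal X^G}f\,d\mu=w_G\int_{W^\perp/G}f\,dv
\end{equation}
for all invariant $f\ge0$.

For the indicator function of $\{\dist(\cdot,W)<t\}$, (\ref{limitmass}) and
(\ref{disintegration}) give $w_Gt^{2d}\le Ct^4$ for all $t$. So $w_G=0$
unless $d=2$. In that case $G$ is a subgroup of $U(2)$ acting freely on
$\mathbb S^3$. Only such groups are considered from now on.

Take $\lambda=N$. For $g\ne1$,
\[
\int_{\C^2}e^{N(\langle gz,z\rangle-|z|^2)}\,dv
=\Big(\frac{2\pi}N\Big)^2\frac1{\det(1-g)},
\]
and the integral converges absolutely. By (\ref{model}) and
(\ref{disintegration}), $b_{N,j}-1$ is $\mu$-integrable and
\begin{equation}\label{sum}
\int(b_{N,j}-1)\,d\mu=\Big(\frac{2\pi}N\Big)^2\sum_Gw_G\,c(G)
\qquad\text{for }j=0,1,N .
\end{equation}
For $j=1$, Proposition \ref{NoLoss} and Lemma \ref{RR} show that the left
side vanishes. Thus
\begin{equation}\label{zero}
\sum_Gw_G\,c(G)=0 .
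\end{equation}
For $j=0$ and $j=N$, Lemma \ref{RR} and (\ref{sum}) now give
$\int(b_{N,j}-\beta_{N,j})\,d\mu\le0$. By (\ref{upper}) and (\ref{MTP}),
almost surely $\beta_{N,j}=b_{N,j}$ on $Z$ for these $j$ as well.

\begin{lemma}\label{Positive}
If $w_G>0$ then $c(G)>0$.
\end{lemma}
\pf
Choose a limit with group $G$ for which the equalities just proved hold. By
Lemma \ref{Strong}, there are sections $s_0,\dots,s_{m-2}$ of $L_i^N$
converging to $1$ and to the linear coordinates on $W$. There is also a
section $\sigma$ of $K^N\otimes L_i^N$ converging to
$1\in\mathcal F_{N,N}$.

Consider the map $(s_1/s_0,\dots,s_{m-2}/s_0)$ on the affine variety
$M_i\setminus\{s_0=0\}$. Let $T_i$ be its fiber over a regular value, these
values tending to $0$. (If $m=2$, $T_i$ is the whole affine variety.) Then
$T_i$ is a smooth Stein surface with trivial normal bundle. Near
$\{0\}\times\mathbb S^3/G$ it converges smoothly to $\{0\}\times\C^2/G$. So
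for large $i$ it contains a strictly pseudoconvex hypersurface close to
$\mathbb S^3/G$.

Since $H_3(T_i)=0$, this hypersurface bounds a compact domain
$Y\subset T_i$. In an affine embedding, $Y$ is strictly pseudoconvex at a
point farthest from the origin. So $Y$ lies on the pseudoconvex side of its
connected boundary, and it is a Stein domain.

By adjunction, $\sigma/s_0$ is a holomorphic section of $K_Y^N$. It has no
zeros near $\partial Y$. As $Y$ contains no compact curve, it has no zeros
at all. Hence $c_1(Y)$ is torsion, and Lemma \ref{Filling} applies. \qed

Since $\mu\ne0$, some $w_G$ is positive. So Lemma \ref{Positive}
contradicts (\ref{zero}), and Theorem \ref{Volume} is proved. \qed

\section{Weak Compactness}\label{WeakCompactness}

We return to the unscaled metrics.

\begin{theorem}\label{Compact}
Every sequence $M_i$ in $\mathcal P$ has a subsequence converging in the
Gromov--Hausdorff topology to a compact length space
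$X=\mathcal R\sqcup\mathcal S$, where
\begin{itemize}
\item[(a)] $\mathcal R$ is an open dense extremal K\"ahler manifold, and the
metrics and complex structures converge smoothly on its compact subsets;
\item[(b)] for $0<s\le1$, $\mathcal S$ is covered by
$C(m,\Lambda,V,C_S)s^{4-n}$ balls of radius $s$;
\item[(c)] $\Vol\mathcal R=\lim\Vol M_i$, and $\mathcal R$ has at most
$C_S^mV$ components.
\end{itemize}
\end{theorem}
\pf
By (\ref{noncollapse}) and ({\it ii}), Gromov's precompactness theorem
applies. We may assume that the curvature radii converge to a $1$-Lipschitz
function $r$ on $X$. Put $\mathcal S=\{r=0\}$. On $\mathcal R=\{r>0\}$ the
bounds (\ref{boundedgeom}) give smooth subconvergence, and the extremal
equation passes to the limit.

Suppose that $\mathcal S$ contains $p$ points at mutual distance at least
$s$. For large $i$ the set $\{r\le s\}\subset M_i$ then contains $p$
disjoint balls of radius $s/3$. By (\ref{noncollapse}) and Theorem
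\ref{Volume}, $p\le Cs^{4-n}$. This proves (b). If $\mathcal S$ contained a
ball of radius $2t\le1$, we would similarly get $\kappa t^n\le Cs^4$ for
every $s>0$. So $\mathcal R$ is dense.

Convergence of volume follows from Theorem \ref{Volume}. Let $u_s$ be a
Lipschitz function of $r/s$, equal to $0$ where $r\le s$ and to $1$ where
$r\ge2s$. Then $\int|\nabla u_s|^2\le Cs^2$. Apply ({\it iii}) to the
restriction of $u_s$ to one component of $\mathcal R$, and let $s\to0$. This
shows that the component has volume at least $C_S^{-m}$. \qed

Another consequence is that the first two terms of the Bergman expansion are
uniform on $\mathcal P$ in the $L^1$ sense.

\begin{corollary}
On $\mathcal P$, for all $k\ge1$ and all $j$,
\[
\int_M\Big|\beta_{k,j}-1-\Big(\frac12-j\Big)\frac Sk\Big|\le C_jk^{-2}.
\]
\end{corollary}
\pf
Theorem \ref{Volume} gives $\Vol\{kr^2<1\}\le Ck^{-2}$ and
$\int_{kr^2\ge1}r^{-6}\le Ck$. By Lemmas \ref{Apriori} and
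\ref{Bergman}(a),(c), the positive part of $E_{k,j}$ has integral
$O(k^{-2})$. By Lemma \ref{Bergman}(b), so does the negative part. \qed

\section{Appendix: Examples}

We prove Theorem \ref{Examples}.

\subsection{Sharpness of the exponent}

Let smooth quartic surfaces degenerate to a quartic with one node. Their
Ricci-flat metrics in the hyperplane class have bounded diameter and
converge to the Ricci-flat orbifold metric \cite{RZ}. Take the product with
a fixed flat polarized abelian variety $T$ of dimension $m-2$. The products
are Ricci-flat, with fixed volume and bounded diameter, so their Sobolev
constants are bounded. The limit is singular along
$\{\text{node}\}\times T$, which proves (a).

\subsection{Necessity of the polarization}

Let $(M,\omega)$ be cscK without holomorphic vector fields, and let $z$ be
normal coordinates at a point. Arezzo and Pacard \cite{AP} construct, for
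small $\epsilon$, cscK metrics $\omega_\epsilon$ on the blow-up, in the
class $[\omega]-2\pi\epsilon^2[E]$. Let $\omega_{BS}$ be the
asymptotically Euclidean Burns--Simanca metric on the blow-up of $\C^m$. The
weighted estimates in the construction (see \cite[Chapter 8]{Sze}) give the
following as $\epsilon\to0$:
\begin{itemize}
\item $\omega_\epsilon\to\omega$ smoothly away from the point, and
$|\Riem|\le C(\epsilon+|z|)^{-2}$ near it;
\item $\omega_\epsilon$ is $(1+o(1))$-bi-Lipschitz to $\omega$ outside
$\{|z|<\epsilon^{2/3}\}$, and to $\epsilon^2\omega_{BS}$ on
$\{|z|<\epsilon^{1/3}\}$.
\end{itemize}
Hence the blow-ups converge to $M$ in the Gromov--Hausdorff sense. The
volume, the scalar curvature and $\int|\Riem|^p$, for $p<m$, converge to
their values on $M$.

Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1,\chi_2$ fixed smooth functions of
$\log|z|/\log\epsilon$ that vary only between the two radii above. Then
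$\|\nabla\chi_a\|_{L^n}\to0$. We have
$\|u\|_{2\gamma}^2\le\|\chi_1u\|_{2\gamma}^2+\|\chi_2u\|_{2\gamma}^2$. Apply
the Sobolev inequalities of $M$ and of $\omega_{BS}$ to the two terms, and
absorb $\int u^2|\nabla\chi_a|^2$ by H\"older's inequality. This shows that
$\omega_\epsilon$ satisfies ({\it iii}) with constant
$\max\{C_S(M),C_S(\omega_{BS})\}+o(1)$. The blow-up again has no holomorphic
vector fields, so the construction can be repeated.

Start with a K\"ahler--Einstein manifold $M_1$ with ample canonical bundle.
Obtain $M_{l+1}$ from $M_l$ by blowing up, one at a time, the points of a
finite $1/l$-dense set. Choose the parameters successively, with
$\epsilon^2$ rational, and so small that the following hold.
\begin{itemize}
\item At stage $l$ the volume, the scalar curvature, the bound on the
Sobolev constant and $\int|\Riem|^p$, for $1\le p\le m-1/l$, change by at
most $2^{-l}$.
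\item A blow-up with parameter $\epsilon$ at stage $l$ produces a ball of
radius $\epsilon$ which, after scaling, is $1/l$-close to a fixed non-flat
unit ball of $\omega_{BS}$.
\item All blow-ups after that one together move the space by less than
$\epsilon/l$ in the Gromov--Hausdorff distance.
\end{itemize}
The $M_l$ satisfy the bounds in (b) and converge to a compact space. Every
open subset of this space contains arbitrarily small balls whose rescalings
converge to the non-flat ball. In a relatively compact part of a smooth
Riemannian manifold they would converge to a Euclidean ball. This proves
(b). \qed

\end{document}
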